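\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\def\R{\mathbb R}
\def\e{\epsilon}
\def\p{\partial}
\def\vt{\vartheta}
\def\cB{\mathcal B}
\def\cE{\mathcal E}

\title{Persistent spiral attractors in three-dimensional systems\\ with strong contraction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study one-parameter families of flows in $\R^3$ that combine a Shilnikov saddle-focus
with a strongly twisting and strongly contracting global return. For an open set of such
families, and for all parameters outside a set of arbitrarily small measure, the maximal
attractor is transitive and contains the saddle-focus. It is the support of a
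Sinai--Ruelle--Bowen (SRB) measure, which describes almost every trajectory in the trapping
region. Typical solutions are therefore chaotic multimodal oscillations with a well-defined
mean interspike interval and with arbitrarily long series of small oscillations. This proves
that spiral attractors exist in dimension three and are persistent in the sense of measure.
No symmetry, invariant foliation, or homoclinic connection is assumed. The return map has
infinitely many folds accumulating on a line where its derivative is unbounded. We control
them by a self-contained parameter exclusion.
\end{abstract}

\section{Introduction}

When the global vector field brings the trajectories that leave a saddle-focus back to it, the
solutions consist of large spikes separated by series of small oscillations. Such multimodal
oscillations occur in models of neurons, chemical reactions, and combustion. In simulations they
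are often irregular, and the trajectory may appear to fill a \emph{spiral attractor}, that is, a
chaotic attractor containing the saddle-focus itself \cite{ACT,BG}. Medvedev and Yoo \cite{MY}
showed that a return mechanism and strong contraction sustain multimodal oscillations near a
subcritical Andronov--Hopf bifurcation, and they estimated the interspike intervals (ISIs).
Their evidence for chaos, in \cite{MY,MY2}, is asymptotic and numerical. Behind these
observations lies a basic question: can the typical solution of such a system remain chaotic
forever, with well-defined statistics?

The question is hardest when the attractor contains the equilibrium. Shilnikov's theorem
\cite{Sh} gives horseshoes near a homoclinic loop, but they have zero volume, and in the
dissipative case arbitrarily small perturbations create stable periodic orbits \cite{OS}. A
robustly transitive attractor in $\R^3$ cannot contain a saddle-focus \cite{MPP}; the robust
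spiral attractor of Turaev and Shilnikov \cite{TS} needs four dimensions. In $\R^3$ one can
only hope for persistence on a set of parameters of positive measure. The existence of such
attractors is a conjecture attributed to Sinai. Pacifico, Rovella, and Viana \cite{PRV} proved
the corresponding statement for a one-dimensional model with infinitely many critical points
and announced an extension to flows. To our knowledge, no proof for flows has been published.

Here we give a proof for systems whose return combines a strong twist with a strong contraction.
This combination is suggested by \cite{MY}. In the linear system $\dot x_1=-x_1$,
$\dot w=(L^{-1}+i)w$, the passage from $x_1=1$ to $|w|=1$ adds $L\ln(1/|w|)$ to the angle and
ends at $x_1=|w|^L$. Thus a weak oscillatory instability produces a twist of order $L$ and a
contraction stronger than any power of $L$. We show that these two effects turn the attracting
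set around a Shilnikov saddle-focus into a genuine chaotic attractor for \emph{most} values of
the phase of the return.

The paper is organized as follows. Section 2 describes the class of systems, states the main
result (Theorem \ref{main}), and lists the properties of the return map. Section 3 contains
estimates along finite orbit segments. In Section 4 we split orbits into blocks and bound the
measure of the points that lose much expansion. In Section 5 we use this bound to select the
parameters for which all folds are followed by expansion. Theorem \ref{main} is proved in
Section 6. Section 7 compares the result and the method with earlier work. The properties of
the return map are verified in Appendix A, which also contains an example.

\section{The model and the main result}

Let $X^0$ be a $C^\infty$ vector field in $\R^3$ that points strictly inward on the boundary of a
compact region $U$. Suppose that $U$ contains a saddle-focus $O$ with eigenvalues
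\[
\lambda,\quad -\lambda(\rho_0\pm i\omega),\qquad \lambda>0,\quad\omega\ne0,\quad 0<\rho_0<1,\quad
\rho_0\notin\mathbb Q .
\]
The inequality $\rho_0<1$ is Shilnikov's condition, and irrationality excludes resonances. Let
$S^1=\R/\mathbb Z$. Suppose that the interior of $U$ contains a flow box
$\Pi=S^1\times[-1,1]\times[-\theta_0,0]$, with coordinates $(x,y,\theta)$ in which
$X^0=\p_\theta$. Put $\Sigma=\Pi\cap\{\theta=0\}$. We assume a return mechanism and a generic
nondegeneracy condition.
\begin{description}
\item[(G1)] Trajectories starting on $\Sigma\cap\{x=0\}$ converge to $O$ without meeting $\Pi$
again. All other trajectories from $\Sigma$, and both unstable separatrices of $O$, reach $\Pi$,
and first do so in $\{\theta=-\theta_0,\ |y|\le y_*\}$, where $y_*<1$. The only complete
trajectory in $U$ that misses $\Sigma\cap\{|y|<1\}$ is $O$.
\item[(G2)] If $G=(G_1,G_2)$ is the first return map of $X^0$ to $\Sigma$, then all critical
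points of $x\mapsto G_2(x,0)$, $0<x<1$, are nondegenerate.
\end{description}
Such fields exist for all $\rho_0$ and $\omega$ as above (Appendix A). We add a twist $L$, a
phase $a\in[0,1]$, and a contraction $\kappa$ inside $\Pi$:
\begin{equation}\label{fam}
X_a=X^0+\sigma_0(y)\bigl[\sigma_1(\theta)(a+Ly)\,\p_x+\sigma_2(\theta)(\ln\kappa)\,y\,\p_y\bigr].
\end{equation}
Here the $\sigma_i\ge0$ are smooth. The function $\sigma_0$ is supported in $(-1,1)$ and equals
$1$ near $[-y_*,y_*]$. The functions $\sigma_1,\sigma_2$ have integral $1$ and are supported in
$(-\theta_0,-\theta_0/2)$ and $(-\theta_0/2,0)$, respectively.

We call a crossing of $\Sigma$ a \emph{spike}, so that the ISIs are the return times. The flow is
denoted by $\varphi^t$. The \emph{basin} of an invariant probability measure $\mu$ is the set of
points along whose trajectories the time average of every continuous function converges to its
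$\mu$-integral. An \emph{SRB measure} has a positive Lyapunov exponent and absolutely continuous
conditional measures on weak unstable manifolds.

\begin{theorem}\label{main}
Let $X^0$ satisfy {\bf(G1)} and {\bf(G2)}. There are $L_0,K_1,c_1>0$ with the following property.
Let $L\ge L_0$ and $0<\kappa\le L^{-K_1}$. For every smooth one-parameter family sufficiently
$C^\infty$-close to \eqref{fam} there is a set $\Omega\subset[0,1]$ of measure at least
$1-L^{-c_1}$ such that, for $a\in\Omega$:
\begin{description}
\item[a)] The flow has an ergodic SRB measure $\mu$ with one positive and one negative Lyapunov
exponent.
\item[b)] The basin of $\mu$ contains Lebesgue almost every point of $U$.
\item[c)] The support of $\mu$ is the whole attractor $\Lambda=\bigcap_{t\ge0}\varphi^t(U)$. In
particular, $\Lambda$ has a dense trajectory and contains the saddle-focus with both unstable
separatrices, and $U$ contains no stable periodic orbit.
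\item[d)] There are $\bar\tau,c_2>0$ such that, for almost every initial condition in $U$, the mean
of the first $n$ ISIs tends to $\bar\tau$, and for every $t>0$ the lower frequency of ISIs longer
than $t$ is at least $c_2e^{-\lambda t}$. Here $\lambda$ is the unstable eigenvalue at the
parameter $a$.
\end{description}
\end{theorem}

\begin{remark}
The perturbations in the theorem are arbitrary. They may change the eigenvalues of $O$ and move
the two separatrices independently. An ISI of length $t$ contains
$\lambda|\omega|t/2\pi+O(1)$ turns around $O$. So by d), series of small oscillations of
arbitrarily great length occur with positive frequency.
\end{remark}

The return map of \eqref{fam} is $(G_1+a+LG_2,\ \kappa G_2)$. We replace $y$ by $\sqrt\kappa\,y$
and restrict the new variable to $[-1,1]$. For a perturbed family we also straighten the stable
manifold of $O$, so that its trace is again $\{x=0\}$. Write $z=(x,y)$ and $\zeta=(z,a)$, and
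denote the resulting return map by $F(\zeta)$ and its derivative in $z$ by $DF$. Let
$\rho=\rho(a)$ be the continuation of $\rho_0$. For $0\le x\le1$ put
\[
r=x(1-x),\qquad h=r^{1-\rho/2},\qquad b=L^2\sqrt\kappa .
\]
Superscripts $(1),(2)$ denote components in the standard basis $e_1,e_2$. A function $u(\zeta)$ is
called \emph{moderate} if $|u|$, $|r\p_xu|$, $|\p_yu|$, and $|\p_au/\ln r|$ are at most $C_0$.

\begin{lemma}\label{map}
There is $C_0$, depending only on $X^0$, such that for the families in Theorem \ref{main} the map
$F$ is $C^3$ on $\{x\ne0\}$, takes all of $\Sigma\setminus\{x=0\}$ into $\{|y|\le b\}$, and has the
following properties.
\begin{description}
\item[(F1)] $\p_xF=r^{\rho-1}(L\phi,\,b\psi)$ and $\p_yF=b\,r^\rho\eta$, where $\phi$, $\psi$, and
the vector $\eta$ are moderate. Also $|\p_aF-e_1|\le b$ and $|\rho-\rho_0|+|\rho'|\le b$.
\item[(F2)] $r\p_x\phi$ is moderate and $|\phi|+|r\p_x\phi|\ge1/C_0$. Both $u=\phi$ and
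$u=r\p_x\phi$ satisfy $|\p_yu|\le b$ and $|\p_au|\le b|\ln r|$.
\item[(F3)] $F(\cdot,a)$ is injective, and $|\det DF|\ge b^3r$.
\item[(F4)] The return time is $\lambda^{-1}|\ln r|+O(1)$. If $|\tilde z-z|\le r/2$, then the return
times of $z$ and $\tilde z$, and their trajectories up to the return, differ by
$O(|\tilde z-z|/r)$. The constants in {\bf(F4)} may depend on $L$ and $\kappa$.
\end{description}
Moreover, a forward or backward half-trajectory contained in $U$ either crosses $\Sigma$ or
converges to $O$.
\end{lemma}

The proof is in Appendix A. Sections 3--6 use nothing else about the family.

\section{The local estimates}

Below, $C$ and $c$ denote large and small positive constants that depend only on $X^0$ and may
change from line to line. We write
\[
b=L^{-K},\qquad\beta=\sqrt b .
\]
We first fix a small $\e>0$, then a large lower bound for $K$, and finally $L_0$. Thus
$C\le L^{\e^2}$ and $bL^C\le b^{3/4}$. By {\bf(F1)},
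\begin{equation}\label{der}
\|DF\|\le CLr^{\rho-1},\qquad \|\p_\zeta DF\|\le CLh^{-2},\qquad
|\det DF|+|\p_\zeta\det DF|\le CLb\,r^{-3}.
\end{equation}
The first two bounds hold for the second row of $DF$ with $b$ in place of $L$. The limits
$P_+(a)$ and $P_-(a)$ of $F$ as $x\to0$ and $x\to1$ do not depend on $y$. One of them is within
$CLr^\rho$ of $F(\zeta)$, and $P_\pm(a)-ae_1$ is $b$-Lipschitz.

Let $\zeta_k=(z_k,a)=(x_k,y_k,a)$ be the orbit of $\zeta$, and let $r_k,h_k,d_k$ be the values of
$r,h,\det DF$ at $\zeta_k$. Put $M_k=DF(\zeta_{k-1})\cdots DF(\zeta_0)$. Given $v_0\ne0$, let
$v_k=M_kv_0$, and let $\vt_k=v_k^{(2)}/v_k^{(1)}$ be its slope. We measure growth by
\[
V_k=h_0\cdots h_{k-1}\,|v_k|/|v_0| .
\]
When $v_0=e_1$ we write $w_k$ and $W_k$. On the singular line we put $F(0,y,a)=P_+(a)$, and we set
$V_k=0$ after a visit to it. The weight $h$ is chosen so that
\begin{equation}\label{step}
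V_{k+1}\le CL\,r_k^{\rho/2}\,V_k .
\end{equation}
Hence the maximal growth per step is about $L$, and a passage near $O$ registers as a loss of
growth, just as a passage near a fold does.

\begin{definition}
A point $\zeta$ is \emph{$(n,\alpha)$-good} if $W_k\ge L^{(1-\alpha)k}$ for $1\le k\le n$. Here
$0\le n\le\infty$. We say \emph{$n$-good} when $\alpha=\e$, and \emph{$n$-tame} when $\alpha=4$.
\end{definition}

By \eqref{step}, for $\alpha\ge\e/2$ and $i<k$,
\begin{equation}\label{rec}
V_k\ge L^{(1-\alpha)(k-i)}V_i>0\quad\Longrightarrow\quad r_i\cdots r_{k-1}\ge L^{-C\alpha(k-i)} .
\end{equation}
If $\zeta$ and $v_0$ depend on a variable, a dot denotes the derivative in it. By the chain rule and
\eqref{der}, the quantities $A_k=\det(v_k,\dot z_k)$ and $B_k=\det(v_k,\dot v_k)$ satisfy
\begin{equation}\label{AB}
A_{k+1}=d_kA_k+\dot a\det(v_{k+1},\p_aF),\qquad
|B_{k+1}|\le|d_kB_k|+CLb\,r_k^{-3}|v_k|^2|\dot\zeta_k| .
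\end{equation}

\begin{lemma}\label{stab}
There is $C_1$ such that the following holds for every $(n,\alpha)$-good point $\zeta$, where
$n\ge1$ and $\e/2\le\alpha\le4$.
\begin{description}
\item[a)] If $|\tilde\zeta_k-\zeta_k|\le L^{-C_1\alpha n}$ for $0\le k<n$, then
$\frac12\le\tilde W_k/W_k\le2$ for $k\le n$.
\item[b)] If $|\tilde\zeta-\zeta|\le L^{1-n-2C_1\alpha n}$, then
$|\tilde\zeta_k-\zeta_k|\le L^{k+C_1\alpha n}|\tilde\zeta-\zeta|$ for $k\le n$, so that a) applies.
\end{description}
\end{lemma}

\begin{proof}
a) If $C_1$ is large, \eqref{rec} gives $|\tilde\zeta_k-\zeta_k|\le L^{-\alpha n}r_k$. So the
products of the weights along the two orbits have ratio close to $1$. Replacing the factors of $M_k$
one at a time, we get
\[
|\tilde w_k-w_k|\le k(CL)^k(r_0\cdots r_{k-1})^{-2}L^{-C_1\alpha n}\le|w_k|/10 .
\]
Part b) follows by induction on $k$ from \eqref{rec}, since the derivative of $\zeta\mapsto\zeta_1$
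has norm at most $CL/r$.
\end{proof}

Next we describe the contracted direction. At $n$-tame points put
$s_n=\langle M_ne_2,w_n\rangle/|w_n|^2$; in particular $s_0=0$. Projection onto $w_n$ gives
\begin{equation}\label{proj}
|M_nu|\ge|w_n|\,|u^{(1)}+s_nu^{(2)}|,\qquad u\in\R^2 .
\end{equation}

\begin{lemma}\label{dir}
{\bf a)} If $|\vt_0|\le1$ and $V_k\ge L^{-4k}$ for $k\le n$, then $W_k\ge V_k/2$ for $k\le n$.

{\bf b)} On the set of $n$-tame points, $|s_n|\le\beta$ and $s_n$ is $\beta$-Lipschitz in $\zeta$.
\end{lemma}

\begin{proof}
Take $v_0=(1,\vt_0)$ as in a), and let $t_k=\langle M_ke_2,v_k\rangle/|v_k|^2$. If $\perp$ denotes
rotation by $\pi/2$, then
\begin{equation}\label{tk}
M_ke_2=t_kv_k+\frac{\det M_k}{|v_k|^2}\,v_k^\perp,\qquad
t_{k+1}-t_k=\det M_k\,\frac{\langle DF(\zeta_k)v_k^\perp,v_{k+1}\rangle}{|v_k|^2|v_{k+1}|^2}.
\end{equation}
We have $|v_k|\ge L^{-4k}$. By \eqref{der} and \eqref{rec}, $|\det M_k|\le(bL^C)^k$. Hence
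$|t_1|\le|\p_yF|/|v_1|\le bL^C$ and $|t_{k+1}-t_k|\le(bL^C)^k$ for $1\le k<n$. It follows that
$|t_k|\le\beta$ and $|M_ke_2|\le\beta|v_k|$ for $1\le k\le n$. Since $w_k=v_k-\vt_0M_ke_2$, this
proves a).

Now let $v_0=e_1$, so that $t_k=s_k$, and let $1\le k<n$. By Lemma \ref{stab}, the bounds
$W_i\ge L^{-4i}$, $i\le k+1$, hold on a ball of radius $L^{-Ck}$ about any $n$-tame point. On this
ball the gradient of $s_{k+1}-s_k$ is at most $(bL^C)^k$. Indeed, by \eqref{der}, each of the $k$
factors of $\det M_k$ keeps its factor $b$ under differentiation, and all other terms in \eqref{tk}
contribute at most $L^{Ck}$. For two tame points farther apart than $L^{-Ck}$ we use the bound on
$|s_{k+1}-s_k|$ itself. Thus $s_{k+1}-s_k$ is $(bL^C)^k$-Lipschitz on the tame set. In the same way,
$s_1$ is $bL^C$-Lipschitz. Summation gives b).
\end{proof}

We extend each $s_n$ to $S^1\times[-1,1]\times[0,1]$ with the same bound and Lipschitz constant. Let
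$s_\infty$ be the uniform limit of a subsequence. For fixed $a$, the solutions of $dx/dy=-s_n$,
$|y|\le b$, are called \emph{$n$-leaves}.

\begin{lemma}\label{leaf}
Let $\zeta$ be $(n,3)$-good, where $1\le n\le\infty$ and $|y|\le b$. Every point $\tilde z$ of the
$n$-leaf through $z$ is $n$-tame, and $|\tilde z_k-z_k|\le\beta^k$ for $1\le k\le n$.
\end{lemma}

\begin{proof}
Let $n<\infty$. Consider the maximal arc of the leaf through $z$ that consists of $n$-tame points. It
is closed, by \eqref{rec}. Parametrize it by $y$. By \eqref{tk},
\[
\dot z_k=(s_k-s_n)w_k+\det M_k\,w_k^\perp/|w_k|^2,\qquad\mbox{so}\qquad|\dot z_k|\le(bL^C)^k,
\quad1\le k\le n .
\]
By \eqref{AB}, $|B_k|\le(bL^C)^k$, so the direction of $w_k$ moves with speed at most $(bL^C)^k$. The
ratio $W_{k+1}/W_k$ depends only on $z_k$ and on this direction. Its logarithmic derivative is
therefore at most $L^C(bL^C)^k$. Hence $\ln W_k$ varies by at most $bL^C$ on the arc, and
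$W_k>L^{-3k}$ there. The arc is thus also open, so it is the whole leaf. The bound on $\dot z_k$ gives
the second claim. The case $n=\infty$ follows by passing to the limit.
\end{proof}

The last lemma of this section shows that a vector which has just reached its maximal size is
nearly horizontal and turns slowly.

\begin{lemma}\label{flat}
Let $m\ge1$ and $V_k\le4V_m$ for $0\le k\le m$. Then $|\vt_m|\le\beta/2$. Suppose also that a
variation of $(\zeta,v_0)$ satisfies $|\dot a|\le\Delta$, $|A_0|\le\Delta|v_0|$, and
$|B_0|\le|v_0|^2|\dot\zeta_0|$. Then
\[
|\dot y_m-\vt_m\dot x_m|\le\tfrac12\beta\Delta,\qquad
|\dot\vt_m|\le\tfrac12\beta(|\dot x_m|+\Delta).
\]
\end{lemma}

\begin{proof}
Multiply $v_0$ by a constant so that $|v_m|=1$. Then $|v_k|\le4$. By \eqref{rec} and \eqref{der}, the
derivative from time $k$ to time $m$ has norm at most $L^{C(m-k)}$. So $|v_k|\ge L^{-C(m-k)}$. Also
$|d_i\cdots d_{k-1}|\le b^{k-i}L^{C(m-i)}$ for $i\le k\le m$. The bound on the second row of $DF$ gives
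$|v_m^{(2)}|\le bL^C$, which is the first claim.

Iterating \eqref{AB}, we get $|A_k|\le L^{C(m-k)}\Delta$ for $k<m$. Since
$|\det(v_m,\p_aF)|\le bL^C$, one more step gives $|A_m|\le bL^C\Delta$. This is the second claim.

For $k<m$ write $\dot z_k=q_kv_k+n_k$, where $n_k\perp v_k$. Then
$|n_k|=|A_k|/|v_k|\le L^{C(m-k)}\Delta$, and therefore $|\dot z_m-q_kv_m|\le L^{C(m-k)}\Delta$. This
bounds $q_k$ and yields $|\dot\zeta_k|\le L^{C(m-k)}(|\dot x_m|+\Delta)$. By \eqref{AB},
\[
|B_m|\le(|\dot x_m|+\Delta)\sum_{k<m}(bL^C)^{m-k}.
\]
It remains to note that $\dot\vt_m=B_m/(v_m^{(1)})^2$.
\end{proof}

\section{The loss of expansion along curves}

In this section we estimate how rarely the growth of $V_k$ falls short of $L^k$. We treat curves in the
phase space and curves along which $a$ varies at the same time. ``Measure'' means outer Lebesgue
measure in the variable $x$.

\begin{definition}
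An \emph{admissible curve with defect $\Delta\in[0,2]$} is a Lipschitz curve
$\zeta(x)=(x,y(x),a(x))$ over a subinterval of $[0,1]$, together with Lipschitz vectors
$v_0=(1,\vt(x))$, such that almost everywhere
\[
|y|\le b,\qquad|\vt|,\ |\dot\vt|\le\beta,\qquad|\dot a|,\ |\dot y-\vt|\le\Delta .
\]
\end{definition}

\begin{definition}
A time $j\ge0$ is \emph{free} if $V_j\ge L^{(j-k)/3}V_k$ for all $k\le j$. The next free time is
$j+p$, where $p\in[1,\infty]$ is the least integer with $V_{j+p}\ge L^{p/3}V_j$. We call $[j,j+p)$ a
\emph{block} of length $p$. The block is \emph{bound} if $\zeta_{j+1}$ is $(p-1)$-good. If
$p<\infty$, its \emph{loss} is the number $\delta\in2^{\mathbb Z}$ with
$\delta L^p\le V_{j+p}/V_j<2\delta L^p$.
\end{definition}

\subsection{The folds}

Divide $(0,1)$ into closed intervals, called \emph{zones}, whose lengths are a small fixed multiple of
$r$, up to a factor $2$. At most $C|\ln r_*|$ zones meet $\{r\ge r_*\}$, and the sum of the maxima of
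$h$ over all zones is at most $C$. Let $Z$ be a zone, and let $I$ be an interval of parameters with
\begin{equation}\label{short}
b\,|\ln r|\,|I|\le\beta\quad\mbox{on }Z .
\end{equation}
On $Z\times[-1,1]\times I$ the function $h$ varies by less than one percent. By {\bf(F2)}, on this set
\begin{equation}\label{alt}
\mbox{either }|\phi|\ge c\mbox{ everywhere,}\qquad\mbox{or }|\p_x\phi|\ge c/r\mbox{ everywhere.}
\end{equation}

For $|\vt|\le1$ and $v_0=(1,\vt)$, define $\chi_k(\zeta,\vt)$ by
$Lr^{\rho-1}\chi_k=v_1^{(1)}+s_k(\zeta_1)v_1^{(2)}$. By {\bf(F1)},
\[
\chi_k-\phi=\frac bL\Bigl(r\vt\eta^{(1)}+s_k(\zeta_1)\bigl(\psi+r\vt\eta^{(2)}\bigr)\Bigr).
\]
Over a zone, this difference is bounded by $b$ and is $(b/r)$-Lipschitz in $x$. The function $\chi_k$
itself is $2b$-Lipschitz in $y$ and in $\vt$, and $2b|\ln r|$-Lipschitz in $a$. These bounds do not
depend on $k$. By \eqref{proj},
\begin{equation}\label{chi}
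\zeta_1\mbox{ is $k$-good and }V_{k+1}\le\delta L^{k+1}\quad\Longrightarrow\quad
|\chi_k|\le2r^{-\rho/2}\delta L^{\e k}.
\end{equation}

\begin{lemma}\label{fold}
Let $k\ge0$ and $\delta>0$. On an admissible curve, the set of $x$ in a given zone for which $\zeta_1$
is $k$-good and $V_{k+1}\le\delta L^{k+1}$ has diameter at most $Ch\delta L^{\e k}$.
\end{lemma}

\begin{proof}
Over the zone $Z$ the parameter varies by at most $2|Z|$, so \eqref{alt} applies. In the first case
$|\chi_k|\ge c$. If the set is not empty, \eqref{chi} then gives $|Z|\le r\le Ch\delta L^{\e k}$. In
the second case $\chi_k$ is monotone along the curve, with slope at least $c/r$ in absolute value, and
the claim again follows from \eqref{chi}.
\end{proof}

\subsection{One block}

A star marks values at a point $x^*$ of the curve.

\begin{lemma}\label{boot}
Consider an admissible curve over a zone, with $\Delta\le2L^{-n}$, $n\ge1$. Suppose that
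$V_k^*\le L^{k/3}$ for $1\le k\le n$ and that $\zeta_1^*$ is $(n-1)$-good. Write $h=h_0^*$. Then for
$|x-x^*|\le hL^{-0.62n}$ and $1\le k\le n$,
\begin{gather}
|\zeta_k-\zeta_k^*|\le L^{-n/5},\label{b1}\\
|\dot\zeta_k-(v_k,0)|\le C\Delta L^{(1+C\e)(k-1)},\qquad
|\dot v_k|\le Ch^{-2}L^{k+C\e(k-1)}.\label{b2}
\end{gather}
If $\zeta_1^*$ is $n$-good, \eqref{b2} also holds for $k=n+1$. The condition $|y|\le b$ is not needed
here.
\end{lemma}

\begin{proof}
Consider the maximal interval about $x^*$, within the stated range, on which \eqref{b1} and
$|v_k|\le h^{-1}L^{0.4k}$ hold for $1\le k\le n$. By \eqref{rec},
$|v_k^*|\le\frac13h^{-1}L^{0.4k}$. On this interval $r_1\cdots r_{k-1}\ge L^{-C\e(k-1)}$ for $k\le n$,
and also for $k=n+1$ if $\zeta^*_1$ is $n$-good.

The vector $\dot\zeta_k-(v_k,0)$ is the image of $(0,\dot y-\vt,\dot a)$ under the derivative of
$\zeta\mapsto\zeta_k$. By {\bf(F1)} its size after the first step is at most $C\Delta$. This gives the
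first bound in \eqref{b2}, and hence $|\dot\zeta_k|\le2h^{-1}L^{0.4k}$ for $1\le k\le n$. Next,
$|\dot v_1|\le CLh^{-2}$ and $\dot v_{j+1}=DF\,\dot v_j+(\p_\zeta DF\,\dot\zeta_j)v_j$. Therefore
\[
|\dot v_k|\le Ch^{-2}L^{C\e(k-1)}\Bigl(L^k+\sum_{j=1}^{k-1}L^{k-j}L^{0.8j}\Bigr),
\]
which gives the second bound. Integrating from $x^*$, we find for $k\le n$ that
\[
|\zeta_k-\zeta_k^*|\le2L^{-0.22n},\qquad|v_k-v_k^*|\le Ch^{-1}L^{(0.38+C\e)k}.
\]
So both defining inequalities are strict, and the interval is the whole range.
\end{proof}

For $k=1$, \eqref{b2} holds on the whole zone with no further assumption.

\begin{lemma}\label{block}
Fix $\delta$ and an admissible curve. Consider the points whose first block is bound, has loss $\delta$,
and has length $p$ with $\Delta\le2L^{1-p}$. There are intervals $J$, integers $p_J$, and numbers $q_J$
such that:
\begin{description}
\item[a)] each of these points lies in an interval $J$ with $p_J=p$;
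\item[b)] the image of $J$ at time $p_J$, with the direction of $v_{p_J}$, is an admissible curve with
defect $\Delta L^{-p_J/4}$, and $|dx/dx_{p_J}|\le q_J$;
\item[c)] $\sum_Jq_J\le C\delta^{1/4}$.
\end{description}
\end{lemma}

\begin{proof}
Put $n=p-1$. Since $L^{p/3}\le V_p\le CLV_n\le CL^{1+n/3}$,
\begin{equation}\label{dp}
\tfrac12L^{-2p/3}\le\delta\le CL^{-2n/3}.
\end{equation}
So at most two values of $p$ occur. Fix one of them and a zone. By Lemma \ref{fold}, the points in
question are covered by $CL^{C\e n}$ intervals of radius $\ell=ch\delta L^{-C_2\e n}$, each centred at
one such point $x^*$ and intersected with the zone. We take $C_2$ large and $c$ small.

On each interval \eqref{b2} holds for $1\le k\le p$. For $n\ge1$ this follows from Lemma \ref{boot},
because $\ell\le hL^{-0.62n}$. Hence
\[
|v_k-v_k^*|\le\frac{\delta L^k}{10h_0^*}\quad(1\le k\le p),\qquad\mbox{while}\qquad
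|v_p^*|\ge\max\Bigl(\frac{\delta L^p}{h_0^*},\,L^{p/3}\Bigr).
\]
By \eqref{b1} and \eqref{rec}, the products $h_0\cdots h_{k-1}$ vary by at most two percent. So
$V_k\le1.3V_p^*$ for $k\le p$, and $V_p\ge0.8V_p^*$. Thus Lemma \ref{flat} applies with $m=p$ on the
whole interval. By \eqref{b2}, $|\dot x_p-v_p^{(1)}|\le CL^{C\e n}\le|v_p^*|/10$. Therefore $\dot x_p$
has constant sign and $\frac12\le|\dot x_p|/|v_p^*|\le2$. Dividing the estimates of Lemma \ref{flat} by
$|\dot x_p|$, we obtain the bounds required in b), with $q_J=2/|v_p^*|$.

Finally, we cut the interval where $x_p$ is an integer. This gives at most $2+4\ell|v_p^*|$ pieces. By
\eqref{dp}, the contribution of the zone to $\sum q_J$ is at most
\[
CL^{C\e n}\Bigl(\frac h{\delta L^p}+h\delta\Bigr)\le ChL^{C\e n}\delta^{1/2}\le Ch\delta^{1/4}.
\]
Summing over the zones proves c).
\end{proof}

\subsection{Sequences of blocks}

On an admissible curve, call a finite block $[j,j+p)$ \emph{regular} if it is bound and if either
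$\Delta=0$ or $p-1\le j/4$. Let $R_j$ be the set of points for which $j$ is free and all blocks before
$j$ are regular.

\begin{lemma}\label{count}
{\bf a)} The set of $x\in R_j$ with $V_j\le L^{j-D}$ has measure at most $C^jL^{-D/8}$.

{\bf b)} Let $k\ge1$. The set of $x\in R_j$ for which the block starting at $j$ is longer than $k$ and
$\zeta_{j+1}$ is $(k-1)$-good has measure at most $C^jL^{-k/2}$.
\end{lemma}

\begin{proof}
Apply Lemma \ref{block} repeatedly. The defect at time $i$ is $\Delta L^{-i/4}$, so regular blocks
satisfy its hypothesis. The points whose first $l$ blocks are regular with losses
$\delta_1,\dots,\delta_l$ are then covered by intervals whose images at the end of these blocks are
admissible curves. The corresponding bounds on the inverse derivatives have sum at most
$\prod_iC\delta_i^{1/4}$. This also bounds the total length of the intervals, because each image has
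length at most $1$.

In a) we have $\prod\delta_i\le L^{-D}$, so $\prod\delta_i^{1/4}\le L^{-D/8}\prod\delta_i^{1/8}$. Sum over
all dyadic $\delta_i\le C$ and over $l\le j$. In b), apply Lemma \ref{fold} to each image curve, with
$k-1$ in place of $k$ and $\delta=L^{-2k/3}$. Summed over the zones, it bounds the measure on that curve
by $CL^{-2k/3+\e k}\le L^{-k/2}$. Pull back and sum as before.
\end{proof}

\section{The choice of the parameters}

From now on the initial vector of an orbit is $e_1$, unless stated otherwise. Put
$m(n)=\lfloor10n/K\rfloor$.

\begin{definition}\label{crit}
A point is \emph{$n$-critical} if one of the following holds:
\begin{description}
\item[i)] $r^{\rho/2}\le L^{-0.6n}$ at this point;
\item[ii)] it is the point $\zeta_j$ of an orbit starting in $\{|y|\le b\}$, where $j\ge m(n)$ is free
and the block starting at $j$ is longer than $n$.
\end{description}
A parameter $a$ satisfies $(H_n)$ if the image of every $n$-critical point with this parameter is
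$n$-good.
\end{definition}

Condition $(H_0)$ is empty, and an $n$-critical point is $(n-1)$-critical. The goal of this section is
the following statement.

\begin{theorem}\label{par}
Outside a set of measure at most $L^{-\e/50}$, every $a\in[0,1]$ satisfies all $(H_n)$.
\end{theorem}

We begin with an observation. Let $\zeta$ be $(n,2\e)$-good, with $|y|\le b$. If $j$ is free, $j+k\le n$,
and there is no free time in $(j,j+k]$, then $L^{(1-2\e)(j+k)}\le W_{j+k}\le L^{k/3}(CL)^j$. Hence
$m(k)\le k\le j/4$. So if $a$ satisfies $(H_1),\dots,(H_{n-1})$, then
\begin{equation}\label{obs}
\mbox{the last free time }j\le n\mbox{ is at least }4n/5,\mbox{ and all blocks before it are regular.}
\end{equation}

\begin{lemma}\label{LD}
Let $n\ge1$. On an admissible curve with $\vt=0$, consider the $(n-1,2\e)$-good points such that
$W_n<L^{(1-\e/2)n}$ and $a$ satisfies $(H_1),\dots,(H_{n-1})$. They form a set of measure at most
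$L^{-\e n/20}$.
\end{lemma}

\begin{proof}
For such a point let $j$ be the last free time not exceeding $n-1$, let $p$ be the length of the block
starting there, and let $k=\lceil\e n\rceil$. By \eqref{obs}, the point is in $R_j$ and $k-1\le j/4$.

If $p>k$, then $\zeta_{j+1}$ is $(k-1)$-good by $(H_{k-1})$. By Lemma \ref{count}b, these points have
measure at most $C^nL^{-\e n/2}$.

If $p\le k$, the block is regular by $(H_{p-1})$. Then $j'=j+p\in[n,2n]$, the point is in $R_{j'}$, and
$W_{j'}\le(CL)^{j'-n}W_n\le C^nL^{j'-\e n/2}$. By Lemma \ref{count}a, these points have measure at most
$C^nL^{-\e n/16}$.
\end{proof}

We shall show that few curves suffice to follow all $n$-critical orbits. The reason is the strong
contraction: the last $m(n)$ steps of the past determine a point and its direction to high accuracy,
once $x$ and $a$ are given.

\begin{lemma}\label{sheet}
Let $n\ge1$ and $m=m(n)$. There are at most $L^{Cm}$ functions $Y(x,a)$ of class $C^2$, each defined on a
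rectangle whose $a$-side is at most $L^{-m}$, such that
\[
|Y|\le b,\qquad|Y_x|,\ |Y_a|,\ |Y_{xx}|,\ |Y_{xa}|\le\beta,
\]
and the following holds. If $j\ge m$ is a free time of an orbit starting in $\{|y|\le b\}$, then for one
of these functions
\[
|y_j-Y(x_j,a)|+|\vt_j-Y_x(x_j,a)|\le L^{-2n}.
\]
\end{lemma}

\begin{proof}
Since $K(m+1)>10n$, an error of $b^{(m+1)/4}$ suffices. For $m=0$ take $Y=0$ on $[0,1]^2$ and use Lemma
\ref{flat}.

Let $m\ge1$. Let $S$ be the set of pairs $(\zeta,v_0)$ with $|y|\le b$, $|v_0|=1$, and $V_k\le V_m$ for
$k\le m$. It contains $(\zeta_{j-m},w_{j-m}/|w_{j-m}|)$. Fix $(\zeta^*,v^*)\in S$. By \eqref{rec} and
\eqref{der}, on a ball of radius $L^{-Cm}$ about this pair, $\zeta_k$, $M_k$, and $V_k$, $k\le m$, have
gradients at most $L^{Cm}$. On the same ball $\det M_m$ and its gradient are at most $(bL^C)^m$. Since
$V_m^*\ge1$, there is a smaller ball, of radius $L^{-C_3m}$, on which $V_k\le4V_m$ and $|v_m|\ge0.9$.

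Let $\Psi(t,u,a)$ be the $m$-th image of $z^*+tv^*+u(v^*)^\perp$ with parameter $a$. By Lemma \ref{flat},
$|\p_t\Psi^{(1)}|\ge1/2$ in the smaller ball. So, for large $C_4$, the equation $x=\Psi^{(1)}$ has a
unique solution $t$ there whenever $|x-x_m^*|$, $|u|$, and $|a-a^*|$ are at most $L^{-C_4m}$. Substituting
it into $\Psi^{(2)}$, we get a function $\mathcal Y(x,a,u)$. Put $Y=\mathcal Y(\cdot,\cdot,0)$. The
bounds on $Y$ follow from Lemma \ref{flat}, applied to variations with $u=0$, $v_0=v^*$, and
$\Delta=|\dot a|$; for these $A_0=B_0=0$. Moreover,
\[
\p_u\mathcal Y=\det M_m/\p_t\Psi^{(1)},\qquad\mbox{so}\qquad
|\p_u\mathcal Y|+|\p_u\p_x\mathcal Y|\le(bL^C)^m .
\]

Suppose that $(\zeta,v_0)\in S$ is within $L^{-C_5m}$ of $(\zeta^*,v^*)$, where $C_5$ is large. Then $z_m$
lies on the graph of $\mathcal Y(\cdot,a,u)$ for some $u$, and $M_mv^*$ is tangent to this graph. The
angle between $M_mv_0$ and $M_mv^*$ is at most $C|\det M_m|$. So the total error is at most
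$(bL^C)^m\le b^{(m+1)/4}$. It remains to let $(\zeta^*,v^*)$ run over an $L^{-C_5m}$-net in $S$.
\end{proof}

\begin{lemma}\label{curves}
For each $n\ge1$ there are at most $Cn(\ln L)L^{Cm(n)}$ admissible curves with $\vt=0$ that have the
following property. If $a$ satisfies $(H_{n-1})$ but not $(H_n)$, then one of the curves contains an
$(n-1,2\e)$-good point with parameter $a$ and with $W_n<L^{(1-\e/2)n}$.
\end{lemma}

\begin{proof}
\emph{The curves.} Take a function $Y$ from Lemma \ref{sheet} and a zone $Z$ on which
$r^{\rho/2}>L^{-0.6n}$ somewhere. There are at most $Cn\ln L$ such zones. Restrict $Y$ to $x\in Z$.
Condition \eqref{short} holds, since
\[
b|\ln r|L^{-m}\le Cb\,K(m+1)(\ln L)L^{-m}\le Cb|\ln b| .
\]
Keep the pair $(Y,Z)$ if the second alternative in \eqref{alt} holds. Then
\[
\chi(x,a)=\chi_{n-1}\bigl((x,Y(x,a),a),\,Y_x(x,a)\bigr)
\]
is monotone in $x$, with slope at least $c/r$ in absolute value, and is $Cb|\ln r|$-Lipschitz in $a$. Let
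$x^c(a)$ be the point of the $x$-side of the rectangle where $|\chi(\cdot,a)|$ is minimal. The function
$x^c$ is $Cbr|\ln r|$-Lipschitz. Put $P(a)=F(x^c(a),Y(x^c(a),a),a)$. By {\bf(F1)}, $P(a)-ae_1$ is
$CLb$-Lipschitz. So $a\mapsto(P(a),a)$, cut at $x=0$, consists of at most three admissible curves with
$\vt=0$ and defect $2$. We take all these curves, and those obtained in the same way from $P_\pm$.

\emph{Reduction.} Let $\zeta_0$ be an $n$-critical point whose image $\zeta_1$ is not $n$-good. By
$(H_{n-1})$, $\zeta_1$ is $(n-1)$-good. It is enough to find a point $\tilde\zeta_1$ on one of the curves,
with the same parameter, such that
\begin{equation}\label{goal}
|\tilde\zeta_k-\zeta_k|\le L^{-n/10},\qquad1\le k\le n .
\end{equation}
Indeed, $\tilde\zeta_1$ is then $(n-1,2\e)$-good by Lemma \ref{stab}a. If it had $W_n\ge L^{(1-\e/2)n}$,
the same lemma with the roles exchanged would show that $\zeta_1$ is $n$-good.

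We shall use the following consequence of Lemma \ref{stab}b, which is trivial for $n=1$. If $\bar\zeta_1$
is $(n-1,2\e)$-good, then
\begin{equation}\label{shadow}
|\tilde\zeta_1-\bar\zeta_1|\le L^{1-1.15n}\quad\Longrightarrow\quad
|\tilde\zeta_k-\bar\zeta_k|\le L^{-n/8},\quad1\le k\le n .
\end{equation}

\emph{Points close to the stable manifold.} If $r_0^{\rho/2}\le L^{-0.6n}$, then $z_1$ is within
$CL^{1-1.2n}$ of $P_+(a)$ or $P_-(a)$. So \eqref{goal} follows from \eqref{shadow}.

\emph{Points close to a fold.} Otherwise, case ii) of Definition \ref{crit} holds. Count time from the free
time in that definition. Then $V_k<L^{k/3}$ for $1\le k\le n$, for a vector with slope $|\vt_0|\le\beta$.
Choose $Y$ by Lemma \ref{sheet}, and let $Z$ be a zone containing $x_0$. By \eqref{chi},
\[
|\chi(x_0,a)|\le3r_0^{-\rho/2}L^{-2n/3+\e n}\le L^{-n/20}.
\]
This rules out the first alternative in \eqref{alt}, so the pair $(Y,Z)$ was kept. Moreover,
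\[
|x^c(a)-x_0|\le Cr_0|\chi(x_0,a)|\le h_0L^{-0.62n}.
\]
Let $\bar z_0$ be the point with abscissa $x^c(a)$ on the straight line through $z_0$ with slope $\vt_0$.
Lemma \ref{boot}, applied to this line with $\Delta=0$, gives $|\bar\zeta_k-\zeta_k|\le L^{-n/5}$ for
$1\le k\le n$. So $\bar\zeta_1$ is $(n-1,2\e)$-good by Lemma \ref{stab}a. By Taylor's formula,
\[
|\bar y_0-Y(x^c(a),a)|\le L^{-2n}+\beta L^{-1.24n}\le L^{-1.2n}.
\]
Hence $|\bar z_1-P(a)|\le L^{-1.2n}$, and \eqref{shadow} gives \eqref{goal} with $\tilde\zeta_1=(P(a),a)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{par}]
On an admissible curve $|da/dx|\le2$. By Lemmas \ref{curves} and \ref{LD}, the parameters for which $(H_n)$
is the first condition to fail have measure at most $Cn(\ln L)L^{Cn/K-\e n/20}$. For large $K$ and $L$ the
sum over $n\ge1$ is at most $L^{-\e/50}$.
\end{proof}

\section{The proof of Theorem \ref{main}}

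Fix a parameter that satisfies all $(H_n)$. A \emph{full curve} is an admissible curve over $[0,1]$ with this
parameter and with $\Delta=0$. Full curves form a compact set in the $C^1$ topology. We denote by $m_\gamma$
the measure $dx$ on a full curve $\gamma$.

Let $\Gamma$ be the set of $\infty$-good points on the circle $\{y=0\}$. Applying Lemma \ref{LD} to the first
$n$ with $W_n<L^{(1-\e/2)n}$, we see that $\Gamma$ has measure at least $0.9$.

\subsection{The growth of curves}

Call a time $n\ge1$ \emph{strong} if $W_n\ge L^{(1-4\e)(n-k)}W_k$ for all $k\le n$. Then
\begin{equation}\label{pliss}
W_N\ge L^{(1-\e)N}\quad\Longrightarrow\quad[1,N]\mbox{ contains at least }N/2\mbox{ strong times.}
\end{equation}
Indeed, the running maximum of $\log_LW_k-(1-4\e)k$ increases only at strong times, by at most $5\e$ each
time, and it reaches $3\e N$.

\begin{lemma}\label{grow}
Let $n$ be a strong time of a point $x^*$ on a circle $\{y=y_0\}$, where $|y_0|\le b$. For
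$|x-x^*|\le4/|w_n^*|$ and $k<n$,
\[
|w_k|\le L^{-0.9(n-k)}|w_n^*|,\qquad r_k\cdots r_{n-1}\ge L^{-C\e(n-k)},\qquad
\tfrac12\le|\dot x_n|/|w_n^*|\le2 .
\]
A subinterval containing $x^*$ is mapped by $F^n$ onto a full curve.
\end{lemma}

\begin{proof}
The first inequality is strict at $x^*$. On the maximal subinterval about $x^*$ where it holds,
$|z_k-z_k^*|\le4L^{-0.9(n-k)}$. Together with \eqref{rec} at $x^*$, this gives the second inequality. Since
$\dot z_i=w_i$, for $k\le n$ we get
\[
|\dot w_k|\le\sum_{i<k}L^{k-i+C\e(n-i)}|w_i|^2\le L^{-1/2-(n-k)}|w_n^*|^2 .
\]
Thus $|w_k-w_k^*|\le4L^{-1/2-(n-k)}|w_n^*|$. So the first inequality stays strict, and the subinterval is the
whole interval. We also get $W_k\le4W_n$. By Lemma \ref{flat}, the image is a graph that satisfies the bounds
of an admissible curve, and the third inequality holds. The graph covers $[x_n^*-2,x_n^*+2]$.
\end{proof}

\subsection{The SRB measure}

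Let $\mathcal J_n$ be the family of subintervals provided by Lemma \ref{grow} for the points of $\Gamma$ with
strong time $n$. Their interiors are components of $\{x:\ x_k\ne0\mbox{ for }k\le n\}$, so distinct ones do not
overlap. Consider the measures
\[
\pi_N=\frac1N\sum_{n\le N}\ \sum_{J\in\mathcal J_n}|J|\,\delta_{F^n(J)}
\]
on the space of full curves, where $\delta_\gamma$ is the point mass. By \eqref{pliss} their masses lie in
$[1/4,1]$. On $J\in\mathcal J_n$ we have $F^n_*(dx|_J)\ge\frac14|J|\,m_{F^n(J)}$. By {\bf(F4)} and Lemma
\ref{grow}, the first $n$ returns from $J$ take time at most $T_1n$, where $T_1$ does not depend on $n$.

Let $t_0>0$ be smaller than all return times. Average the images under the flow of the measure $dx$ on
$\{y=0\}$ over the time interval $[0,T_1N+t_0]$. Along a subsequence, these averages converge to an invariant
probability measure $\bar\mu$, and $\pi_N$ converges to some $\pi\ne0$. For some $c'>0$,
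\[
\bar\mu\ge c'\nu,\qquad\mbox{where}\quad\nu=\int_0^{t_0}\!\!\int\varphi^t_*m_\gamma\,d\pi(\gamma)\,dt .
\]
Every $\gamma$ in the support of $\pi$ is a limit of curves $F^n(J)$ with $n\to\infty$. By Lemma \ref{grow},
all its preimages exist, $F^{-k}$ contracts it by a factor $CL^{-0.9k}$, and
$r_{-1}\cdots r_{-k}\ge L^{-C\e k}$. By {\bf(F4)}, the backward trajectories of any two points of $\gamma$
approach each other exponentially, after a shift of time. So $\gamma$ lies in one weak unstable manifold, and
all its points have the same backward time averages.

We now use Hopf's argument. For $\bar\mu$-almost every point, the forward and backward time averages are given by
the same ergodic measure. Hence, for $\pi$-almost every $\gamma$, almost all of $\gamma$ lies in the basin of
one ergodic measure $\mu_\gamma$. Fix such a curve $\gamma_0$ in the support of $\pi$. Put
$\mu=\mu_{\gamma_0}$, and let $\cB$ be its basin.

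By Lemma \ref{leaf}, \eqref{rec}, and {\bf(F4)}, all points of the $\infty$-leaf through a point of $\Gamma$ have
the same forward time averages. The function $s_\infty$ is bounded by $\beta$ and is $\beta$-Lipschitz. So the
projection along $\infty$-leaves from a full curve to $\{y=0\}$, lifted to $\R$, is bi-Lipschitz with constant
close to $1$. Projecting first $\gamma_0$ and then any other full curve, we obtain
\begin{equation}\label{half}
m_\gamma(\cB)\ge1/2\quad\mbox{for every full curve }\gamma .
\end{equation}
In particular, $\mu_\gamma=\mu$ for $\pi$-almost every $\gamma$, and $\nu$ is concentrated on $\cB$. The
restriction of $\bar\mu$ to $\cB$ is $\bar\mu(\cB)\mu$. Therefore
\begin{equation}\label{dom}
\mu\ge c'\nu .
\end{equation}

Along the backward orbits of the curves $\gamma$, the tangent vector is contracted exponentially, and
$|d_{-1}\cdots d_{-k}|\le(bL^C)^k$. The $k$ returns take time $O(k)$. So $\mu$ has a positive exponent, and the
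sum of its exponents is negative. Suppose that the conditional measures of $\mu$ on weak unstable manifolds were
singular. Then a set of full $\mu$-measure would meet each of these manifolds in a set of zero area. Such a set
has $\nu$-measure zero, which contradicts \eqref{dom}. The absolutely continuous part of $\mu$ is therefore not
zero. It is invariant, so by ergodicity it equals $\mu$. This proves a).

\subsection{The basin}

Let $\cE$ be the set of points in the strip $\{|y|\le b\}$ all of whose blocks are bound. We first show that almost
every point of $\cE$ is in $\cB$. Fix a horizontal circle. By Lemma \ref{count}b with $k\to\infty$, almost no
point of $\cE$ on it has an infinite block. By Lemma \ref{count}a and the Borel--Cantelli lemma, almost every
point of $\cE$ has $W_j\ge L^{(1-\e)j}$ at all large free times. By \eqref{pliss}, it has infinitely many strong
times. By Lemma \ref{grow} and \eqref{half}, it is the centre of arbitrarily short intervals in which $\cB$ has
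relative measure at least $1/32$. The claim follows from the Lebesgue density theorem and Fubini's theorem.

A point can fail to be in $\cE$ because $(H_n)$ requires a past of length $m(n)$. For $z\notin\cE$, let $t-1$ be
the start of the first block that is not bound, and let $n$ be the largest integer for which $z_t$ is $n$-good.
We write $t=t(z)$ and $n=n(z)$.

\begin{lemma}\label{restart}
{\bf a)} If $z\notin\cE$, then $n\ge Kt/20$ and $|\det DF^t(z)|\ge L^{-Cn}$.

{\bf b)} If $z\notin\cE$ is $N$-good, $N\ge1$, then $t\ge4N/5$. These points form a set of area at most
$L^{-KN/100}$.
\end{lemma}

\begin{proof}
The block starting at $t-1$ is longer than $n+1$, and by $(H_{n+1})$ the point $z_{t-1}$ is not $(n+1)$-critical.
Hence $t\le m(n+1)\le10(n+1)/K$ and $r_{t-1}\ge L^{-C(n+1)}$. The first inequality gives $n\ge Kt/20$. Since $t-1$
is free, $r_0\cdots r_{t-2}\ge L^{-Ct}$. Now {\bf(F3)} gives
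$|\det DF^t|\ge L^{-3Kt-Ct-C(n+1)}\ge L^{-Cn}$, where $C$ does not depend on $K$.

The first claim in b) follows from \eqref{obs}. By a) and Lemma \ref{count}b with $k=\lceil Kt/20\rceil$, the
points with a given value of $t$ have measure at most $C^tL^{-Kt/40}$ on each horizontal circle. Sum over
$t\ge4N/5$.
\end{proof}

Starting from $z^0=z$, and as long as $z^{i-1}\notin\cE$, put
\[
t_i=t(z^{i-1}),\qquad n_i=n(z^{i-1}),\qquad z^i=F^{t_i}(z^{i-1}).
\]
We call the passage to $z^i$, with the initial vector reset to $e_1$, a \emph{restart}. The point $z^i$ is
$n_i$-good. By Lemma \ref{restart},
\begin{equation}\label{double}
t_{i+1}\ge2t_i,\qquad n_{i+1}\ge2n_i .
\end{equation}
So $z^i=F^T(z)$, where $T\le2t_i\le n_i$ and $|\det DF^T(z)|\ge L^{-Cn_i}$. Since $F$ is injective, the set of $z$
for which $n_i=N$ and $z^i\notin\cE$ for some $i$ has area at most $NL^{CN-KN/100}$. For large $K$ this is
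summable in $N$. Hence almost every point of the strip reaches $\cE$ after finitely many restarts.

Since $F$ is a local diffeomorphism, almost every point of $\Sigma$ is therefore in $\cB$. Every trajectory in $U$
outside the stable manifold of $O$ crosses $\Sigma$. This proves b).

\subsection{The support}

Let $\Lambda'$ be the support of $\mu$. It is closed, invariant, and contained in $\Lambda$. By \eqref{dom} it
contains $\gamma_0$. This curve reaches the stable manifold of $O$ from both sides, so $\Lambda'$ contains $O$ and
both unstable separatrices. By Lemma \ref{map}, it remains to show that $z_0\in\Lambda'$ whenever $z_0\in\Sigma$ has
an infinite backward orbit $(z_{-k})$.

If $z_{-n}$ is $(n,3)$-good, its $n$-leaf crosses the strip without meeting $\{x=0\}$, and so it meets $\gamma_0$.
By Lemma \ref{leaf},
\begin{equation}\label{near}
z_{-n}\mbox{ is $(n,3)$-good}\quad\Longrightarrow\quad\operatorname{dist}(z_0,\Lambda')\le\beta^n .
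\end{equation}

For large $N$, run the restart procedure from $z_{-N}$. Let $T\le-N/2$ be the last restart time not exceeding
$-N/2$, counting $-N$ as one. Follow the vector $e_1$ from time $T$, and let $-j$ be its last free time not
exceeding $0$. We claim that $z_{-j+1}$ is $j$-good. The block starting at $-j$ is longer than $j$, so this is clear
if it is bound. If it is not, there is a next restart time $T'\in(-N/2,\,-j+1]$. By \eqref{double}, $T'-T\ge N/4$.
Then $-j-T\ge N/4-1\ge m(j)$, and $(H_j)$ proves the claim.

If $j$ is unbounded as $N\to\infty$, then $z_0\in\Lambda'$ by \eqref{near}. Otherwise we may assume that $j$ is
fixed. Let $l\in[T,-j]$ be a time where $V$ is minimal. Since $V_{-j}\ge L^{(-j-T)/3}V_l$, \eqref{step} shows that
$n=-j-l-1$ tends to infinity with $N$. By Lemma \ref{flat} with $m=1$, $|\vt_{l+1}|\le\beta$. Also
$V_{l+1+k}\ge V_l\ge V_{l+1}/(CL)$ for $k\le n$. By Lemma \ref{dir}a, $z_{l+1}$ is $(n,3)$-good. Applying
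\eqref{near} to $z_{-j}$, we get $z_{-j}\in\Lambda'$, and hence $z_0\in\Lambda'$.

Thus $\Lambda'=\Lambda$. Since $\mu$ is ergodic, $\mu$-almost every trajectory is dense in $\Lambda$. This proves c).

\subsection{The interspike intervals}

Let $u\ge0$ be a continuous function with compact support in the interior of $\Sigma$, and let $\sigma\ge0$ be a
continuous function supported in $(0,t_0)$ with integral $1$. The formula $\varphi^t(z)\mapsto u(z)\sigma(t)$
defines a continuous function on $U$, extended by zero. So along any trajectory in $\cB$, the sum of $u$ over the
spikes up to time $T$, divided by $T$, has a limit that does not depend on the trajectory. By \eqref{dom}, this limit
is at least $c'\iint u\,dm_\gamma\,d\pi$.

Taking $u=1$ on the strip shows that the spikes occur at a positive rate $1/\bar\tau$. By {\bf(F4)}, the return time
exceeds $t$ on a set $\{0<r<c''e^{-\lambda t}\}$. Taking $u\le1$ supported in this set gives the lower bound in d).
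Theorem \ref{main} is proved, with $c_1=\e/50$. \qed

\section{Discussion}

We have shown that strong twist and strong contraction produce a transitive attractor containing a saddle-focus, for
most parameters in an open set of families. The transitivity cannot be made $C^1$-robust \cite{MPP}. In this respect
the spiral attractor resembles the contracting Lorenz attractor of Rovella \cite{Rov}. That attractor, however, has
real eigenvalues and an invariant contracting foliation, which reduces the problem to one dimension. The folds of a
spiral return map rule out such a reduction.

The closest earlier work is that of Pacifico, Rovella, and Viana \cite{PRV}, continued by Ara\'ujo and Pacifico
\cite{AP}. It concerns one-dimensional maps that model the unfolding of a double homoclinic loop. Our families are
different, and we do not claim the result for those unfoldings. H\'enon-like attractors near saddle-focus loops were
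found in \cite{PR,Ho}, and Rodrigues \cite{Ro} recently obtained large strange attractors near a Shilnikov--Hopf
bifurcation. These attractors lie in regions where the return map is smooth. They do not contain the equilibrium, and
their ISIs are bounded. SRB measures for some R\"ossler systems were obtained by Caby \cite{Ca}.

The proof uses several known ideas. Binding to critical orbits, locating folds by means of contracted directions, and
excluding parameters for a slowly growing number of critical approximations are due to Benedicks and Carleson
\cite{BC}; see also \cite{MV,WY1}. Wang and Young \cite{WY2} used a strong twist as a source of strange attractors.
Takahasi and Wang \cite{TW} obtained asymptotically full measure of parameters for circle maps with a large twist and
logarithmic singularities. Lemma \ref{block} is a one-step expansion estimate in the spirit of Chernov \cite{Ch}. Free
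and strong times are versions of the hyperbolic times in \cite{ABV}, and Section 6.2 follows the scheme of
\cite{BY,ABV}. For H\'enon maps, the analogue of part b) is due to Benedicks and Viana \cite{BV}.

Two features allow us to handle infinitely many folds. The weight $h$ puts passages near the equilibrium and passages
near folds on the same scale. In addition, the required growth is so close to the maximal one that crude derivative
bounds can replace a fine distortion analysis.

The theorem has limits. The constants $L_0$ and $K_1$ are not explicit, and we say nothing about particular parameter
values in the combustion model of \cite{MY}. Our saddle-focus has a two-dimensional stable manifold, so the small
oscillations between spikes decay. In \cite{MY} it has a two-dimensional unstable manifold, and they grow. The folds
near such an equilibrium have a different geometry, and that case is not covered here.

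\appendix
\renewcommand{\theequation}{A.\arabic{equation}}
\setcounter{equation}{0}
\section*{Appendix A.}

\emph{Proof of Lemma \ref{map}.} We use Sternberg's theorem \cite{St}, with continuous dependence on the family
\cite{Bo}, in the following form. Near a nonresonant hyperbolic equilibrium, a $C^\infty$ field is linear in a smooth
chart. Every family sufficiently $C^\infty$-close to this field is linearized by charts that are jointly $C^4$ in the
point and the parameter, and $C^4$-close to a linearizing chart of the field. For \eqref{fam} itself only the first
statement is needed, since $X_a=X^0$ near $O$.

In the chart, $\dot\xi=\lambda\xi$ and $\dot w=-\lambda(\rho+i\omega)w$, where $(\xi,w)\in\R\times\mathbb C$. After a
fixed time, a point of $\Sigma$ with small $|x|$ is at $(xA,B_0)$. Here $A$ and $B_0$ are nonvanishing $C^3$ functions
of $(x,y)$. The trajectory reaches $|\xi|=1$ after a further time $\lambda^{-1}\ln(1/|xA|)$, and then follows a
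separatrix. Hence
\begin{equation}\label{form}
G(x,y)=H_\pm\bigl(B(x,y)\,|x|^{\rho+i\omega}\bigr),\qquad\pm x>0,
\end{equation}
where $B\ne0$ and $H_\pm$ are local diffeomorphisms from a neighbourhood of $0\in\mathbb C$ to $\Sigma$. The explicit
solution of the linear system also gives {\bf(F4)}.

By \eqref{form}, the functions $r^{1-\rho}\p_xG$ and $r^{-\rho}\p_yG$ are bounded, together with their derivatives of
order at most two with respect to $r\p_x$ and $\p_y$. Since the flow is transverse to $\Sigma$, Liouville's formula
gives $|\det DG|\ge cr^{2\rho-1}$. Furthermore, as $x\to\pm0$,
\[
r^{1-\rho}\p_xG_2(x,0)=\operatorname{Re}\bigl(c_\pm|x|^{i\omega}\bigr)+o(1),\qquad c_\pm\ne0,
\]
and $r\p_x$ may be applied to this relation. Since $\omega\ne0$, the left side and its $r\p_x$-derivative are not
simultaneously small near $x=0$. By {\bf(G2)}, the same is true on all of $(0,1)$.

For the family \eqref{fam},
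\[
F(x,y,a)=\bigl(a+(G_1+LG_2)(x,\sqrt\kappa\,y),\ \sqrt\kappa\,G_2(x,\sqrt\kappa\,y)\bigr).
\]
Thus $\phi=r^{1-\rho}\p_x(G_2+L^{-1}G_1)$, evaluated at $(x,\sqrt\kappa\,y)$. Since $\sqrt\kappa=bL^{-2}$, properties
{\bf(F1)}--{\bf(F3)} follow with room to spare. For a nearby family the return map again has the form \eqref{form}.
Its data $H_\pm,B,\rho,\omega$ depend on $a$ and are $C^3$-close to those for \eqref{fam}. Differentiation of the
exponent in $a$ produces a small multiple of $\ln|x|$, which {\bf(F1)} and {\bf(F2)} allow. The remaining estimates
are uniform in the phase $|x|^{i\omega}$. Hence all of them persist.

Finally, by {\bf(G1)} and compactness, a complete trajectory of a nearby field that stays in $U$ and misses the
interior of $\Sigma$ lies close to $O$. By hyperbolicity it is $O$. Applying this to limit sets gives the last
assertion of the lemma. \qed

\medskip
\emph{An example.} Take a Cherry field on the two-torus \cite{PM}. It has a closed transversal and two equilibria, a
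source and a saddle. One stable separatrix comes from the source and the other from the transversal. Every
nonconstant forward trajectory reaches the transversal or converges to the saddle, and both unstable separatrices reach
the transversal. We may assume that near the saddle the field is $\dot\xi=\xi$, $\dot u=-\rho_0u$.

Add the equation $\dot y=-\rho_0y$. Let $U$ be the product of $[-2,2]$ and the torus with a small disc about the
source removed. Round the corners and embed $U$ in $\R^3$. Let $\Sigma$ be the product of the transversal and
$[-1,1]$. Put $w=u+iy$. Inside a thin cylinder about the $\xi$-axis, add to $\dot w$ the term $-i\omega w$, multiplied
by a bump function that equals $1$ near the saddle. This turns the saddle into a saddle-focus and changes neither the
equation for $\xi$ nor that for $|w|$. Trajectories that leave the cylinder follow the unstable separatrices to
$\Sigma$, and outside the cylinder $|y|$ decays. So {\bf(G1)} holds. As shown above, the critical points of
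$G_2(\cdot,0)$ near $x=0$ are nondegenerate. The rest of the curve $G(\cdot,0)$ is a compact embedded arc. A small
perturbation of the field puts it in general position with respect to the circles $y=\mbox{const}$, which gives
{\bf(G2)}.

\end{document}
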